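\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sg}[1]{\lVert#1\rVert_{\psi}}

\title{Approximate edit distance in an asymmetric stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the asymmetric streaming model a pattern sits in read-only memory, a text is read once, and only working memory is charged. For strings of length $n$, the best space bound for a $(1+\eps)$-approximation of their edit distance has been $\tOh(\sqrt n/\eps)$, and no fixed approximation factor was known in $n^{o(1)}$ space. We prove the following for all $\eps\ge(\log n)^{-1/21}$:
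\begin{itemize}
\item There is a deterministic one-pass $(1+\eps)$-approximation algorithm which uses $n^{\Oh(\log\log\log n/\log\log n)}=n^{o(1)}$ bits of space.
\item In the same space it can approximate, at any moment, the edit distance between any suffix of the text and any substring of the pattern.
\end{itemize}
The algorithm builds on the idea of Clifford and Starikovskaya of letting the pattern stand in for the text at geometrically growing distance scales. We combine it with a one-way protocol which removes almost all of the error of this substitution while remembering very few blocks of the text.
\end{abstract}

\section{Introduction}
We ask how much memory is needed to approximate the edit distance between a stream and a known string. The edit distance $\ED(X,Y)$ is the least number of insertions, deletions and substitutions which turn $X$ into $Y$. In the asymmetric streaming model we may read a pattern $P$ freely, while a text $T$ arrives one symbol at a time. Both have length at most $n$, over an alphabet of polynomial size. We give the first algorithm in this model which finds a $(1+\eps)$-approximation of $d=\ED(T,P)$, that is a number in $[d,(1+\eps)d]$, in subpolynomial space.

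Saks and Seshadhri introduced the model in 2013 and gave a $(1+\eps)$-approximation in $\tOh_\eps(\sqrt n)$ space for the distance without substitutions~\cite{SS13}. Cheng et al.\ obtained $\tOh(\sqrt n/\eps)$ space for the edit distance itself, and also an $\Oh(2^{1/\gamma})$-approximation in $\tOh(n^\gamma)$ space for every constant $\gamma>0$~\cite{CFH21,FHRS20}. Li and Zheng asked how far these bounds can be lowered. They achieved factor $3+\eps$ in $\tOh(\sqrt d)$ space and factor $2^{\Oh(1/\gamma)}$ in $\tOh(d^\gamma)$ space~\cite{LZ21}. To our knowledge it has remained open whether factor $1+\eps$ is possible in $n^{0.49}$ space, and whether any one constant factor is possible in $n^\gamma$ space for all $\gamma>0$.

Our starting point is the protocol of Clifford and Starikovskaya for approximate Hamming distances when both players know the pattern~\cite{CS16}. For each of a geometric sequence of thresholds it cuts the text into blocks with few errors each. One partial block is replaced by a piece of the pattern, and linear sketches handle the rest. For edit distance we have no such sketches. We can replace \emph{every} block by pieces of the pattern, but the resulting error is comparable with the distance itself and multiplies from one scale to the next. We isolate the task of removing this error as a communication problem.

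Some notation is needed. Logarithms are binary, and we assume that $n$ is sufficiently large, as otherwise the text can be stored. Put
\[\delta=\log\log\log n/\log\log n.\]
Let $M$ be the least power of two with $M^{20}\ge\log n$, and let $m=M^D$ be the least power of $M$ with $m\ge n^{1/\log\log n}$. Then $D\le M^{20}$ and $m\le n^\delta$. Lipschitz constants refer to the $\ell_1$ norm $\norm{\cdot}$ on $\mathbb R^2$. The \emph{product} of two non-negative functions on $\mathbb R^2$ is
\[(F\otimes F')(a,b)=\inf_c\,\bigl(F(a,c)+F'(c,b)\bigr).\]
It is associative and monotone, and it is $1$-Lipschitz if both factors are. In the next problem, think of $F_i(s,s')$ as the cost of aligning the $i$th block from diagonal $s$ to diagonal $s'$, and of $G_i$ as the cost of its replacement.

\begin{problem}\label{prob:comm}
Alice holds $1$-Lipschitz functions $F_1,\ldots,F_m$. Both she and Bob hold $1$-Lipschitz functions $G_1,\ldots,G_m$ such that, for all $i,s,s'$,
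\[|s-s'|\le F_i(s,s')\le G_i(s,s')\le F_i(s,s')+1.\]
Alice sends some of the $F_i$ and a bit string. Writing $F=F_1\otimes\cdots\otimes F_m$, Bob must produce a function $U$ with
\begin{equation}\label{eq:goal}
F(p)\le U(p)\le F(p)+(F(p)+m)/M\qquad\text{for all }p\in[-n,n]^2.
\end{equation}
\end{problem}

Without any message Bob achieves additive error $m$. To do substantially better, on all inputs $p$ at once, he needs only a tiny fraction of Alice's functions.

\begin{theorem}\label{th:comm}
Problem~\ref{prob:comm} has a deterministic protocol in which Alice sends $m^{\Oh(\delta)}$ of her functions and $m^{\Oh(\delta)}$ further bits.
\end{theorem}

Applying this protocol once per distance scale solves a streaming problem more general than the one we began with.

\begin{problem}\label{prob:stream}
The pattern $P$ is in read-only memory and $T$ arrives in a stream. At any moment we may be given the length of a suffix $X$ of the text read so far and the endpoints of a substring $Y$ of $P$. We must return a $(1+\eps)$-approximation of $\ED(X,Y)$.
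\end{problem}

\begin{theorem}\label{th:stream}
For $(\log n)^{-1/21}\le\eps\le1$, there is a deterministic algorithm for Problem~\ref{prob:stream} which uses $n^{\Oh(\log\log\log n/\log\log n)}$ bits of space. The same holds if substitutions are not allowed.
\end{theorem}

Taking $X=T$ and $Y=P$ answers both open questions. Minimising over $X$ with $Y=P$ approximates, after each symbol, the cost of the best occurrence of $P$ ending there. The version without substitutions gives the length of a longest common subsequence to within an additive $\eps n$, deterministically.

Our improvement concerns space, and the bound includes all scratch space. The earlier algorithms run in polynomial time, whereas ours contains an exhaustive search taking $2^{n^{o(1)}}$ time. With random bits the expected time falls to $n^{\Oh(\log n)}$ and the answers remain always correct. We do not obtain polynomial time.

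\subsection{Related work and lower bounds}
For large alphabets, exact edit distance needs $\Omega(n)$ space in this model and a $(1+\eps)$-approximation needs $\Omega(1/\eps)$~\cite{LZ21}. A deterministic \emph{multiplicative} $(1+\eps)$-approximation of the longest common subsequence needs $\Omega(\sqrt n)$ space for constant $\eps$~\cite{EJ08,GG10}. Theorem~\ref{th:stream} therefore separates two problems which until now had the same upper bound. When the pattern is not available, streaming algorithms are known for matching with at most $k$ edits in space polynomial in $k$ and $\log n$~\cite{KPS21,BK23}. The streaming bounds of~\cite{CS16} for Hamming distance were improved in~\cite{CGK20,SSU20,Uzn26}.

We borrow several ideas besides that of~\cite{CS16}. Farhadi et al.~\cite{FHRS20} already replace text blocks recursively by close substrings of the pattern, losing a constant factor per level, and use Savitch's recursion to save scratch space. The design of our protocol follows OpenAI's recent almost-linear time approximation scheme for edit distance~\cite{OAI26}. From it we take a tree whose estimates decrease over rounds, online prediction inside narrow bands, the telescoping variance bound on band widths, which is related to work of Mao and Rubinstein~\cite{MR26}, and the counting of calls by height and round. That algorithm stores both strings and bounds the number of \emph{entries} it evaluates. We must instead discard almost all of the $F_i$ entirely, using one sample for all entries. For this we use precision sampling~\cite{AKO10} in the form of multilevel Monte Carlo~\cite{Gil08}. No result of these papers is used as a black box.

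\section{Overview}
\subsection{Communication complexity}
Place the $m$ functions at the leaves of a complete $M$-ary tree. The value at a node is a minimum, over routes through its children, of a sum of $M$ terms. One such sum can be estimated from a few children, but there are too many routes to estimate all of them in this way. Bob therefore works in rounds. He predicts a distribution on routes from the values of \emph{all} children in earlier rounds, and estimates its current cost from a \emph{few} children.

Stepping down the tree within a round multiplies the number of functions he needs by $(\log M)^{\Oh(1)}$. Stepping back a round multiplies it by $M^{\Oh(1)}$. The number of rounds must thus be far below the depth $D$, although prediction errors add up over all $D$ levels. This is possible because an optimal alignment is nearly straight at most nodes, and nearly straight routes have similar costs.

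\subsection{A small space streaming algorithm}
Let $\mu(X)$ be the least edit distance between $X$ and a possibly empty substring of $P$. Splitting an alignment shows that
\begin{equation}\label{eq:super}
\mu(XX')\ge\mu(X)+\mu(X').
\end{equation}
At level $\ell$ we cut the text into blocks $X$ with $\mu(X)\ge m^\ell$. Each has a \emph{stand-in}, made of a few substrings of $P$, at distance $\Oh(m^\ell)$ from it. A block of level $\ell+1$ consists of at most $m$ blocks of level $\ell$, and their stand-ins supply the functions $G_i$. The error left by Theorem~\ref{th:comm} is an $\Oh(1/M)$ fraction of the distance from the new block to any substring of $P$. There are at most $\log\log n$ levels above level $0$, so these errors stay small. As in~\cite{CS16}, a query uses a level whose threshold is small compared with the answer, and replaces its one partial block by part of the stand-in.

\section{Communication complexity}\label{sec:comm}
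In this section we prove Theorem~\ref{th:comm}.

\subsection{Predicting a route}
We use the optimistic exponential weights rule of Steinhardt and Liang~\cite{SL14}, specialised to decreasing costs.

\begin{lemma}\label{lm:learn}
Let $\mathcal A$ be a finite set and $\omega,w>0$. There is a rule which computes a distribution $\pi^t$ on $\mathcal A$ from functions $C^0,\ldots,C^{t-1}:\mathcal A\to\mathbb R$ and has the following property. If $C^0\ge C^1\ge\cdots\ge C^R\ge C^0-w$ and $\max C^t-\min C^t\le\omega$ for all $t$, then for every $r\in\mathcal A$,
\[\sum_{t=1}^R\E_{\pi^t}C^t\le\sum_{t=1}^RC^t(r)+2\sqrt{\omega w\ln|\mathcal A|}.\]
\end{lemma}
\begin{proof}
Assume $|\mathcal A|>1$ and let $\theta=\sqrt{\ln|\mathcal A|/(\omega w)}$. Put $z^t=\min(C^{t-1}-C^t)$ and $g^t=C^{t-1}-C^t-z^t$. Then $0\le g^t\le2\omega$ and $\sum_tg^t(r)\le w$, so $\sum_tg^t(r)^2\le2\omega w$. Define
\[W^t(r)=\exp\Bigl(-\sum_{\tau=1}^t\bigl(\theta C^\tau(r)+\tfrac12\theta^2g^\tau(r)^2\bigr)\Bigr)\]
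and $\pi^t(r)=W^{t-1}(r)e^{-\theta(C^{t-1}(r)-z^t)}/\mathcal Z$, where $\mathcal Z$ normalises. The constant $z^t$ cancels, so $\pi^t$ does not depend on $C^t$. Take expectations under $\pi^t$. Jensen's inequality and the bound $e^{x-x^2/2}\le1+x$ for $x\ge0$ give
\begin{align*}
\textstyle\sum_rW^{t-1}(r)&=\mathcal Z\,\E e^{\theta(C^t+g^t)}\ge\mathcal Ze^{\theta\E C^t+\theta\E g^t},\\
\textstyle\sum_rW^t(r)&=\mathcal Z\,\E e^{\theta g^t-(\theta g^t)^2/2}\le\mathcal Ze^{\theta\E g^t}.
\end{align*}
Hence $W^R(r)\le|\mathcal A|\exp(-\theta\sum_t\E_{\pi^t}C^t)$. Taking logarithms bounds the excess cost by $\theta\omega w+\ln|\mathcal A|/\theta$.
\end{proof}

\subsection{The protocol}
We fix the parameters
\[R=M^{19},\quad K=M^2,\quad\eta=M^{-22},\quad J=33\log M,\quad\lambda=\lceil2\log J\rceil.\]
Consider the complete $M$-ary tree with leaves $1,\ldots,m$. For a node $v$, let its \emph{weight} $w_v$ be the number of leaves below it, and let $F_v$ and $G_v$ be the products of the $F_i$ and of the $G_i$ over these leaves. Then $F_v\le G_v\le F_v+w_v$. When an internal node $v$ is fixed we write $w=w_v$, and the subscript $i\in[1,M]$ refers to its $i$th child.

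\begin{definition}
The \emph{grid} of $v$ is $(\eta w/M)\mathbb Z$. A \emph{band} $(q,\beta)$ consists of a pair $q=(s_0,s_M)$ of grid points and a power of two $\beta\in[\eta,4K]$. A \emph{route} in this band is a sequence $r=(s_0,\ldots,s_M)$ of grid points with these endpoints such that
\[\bigl|s_i-s_0-\tfrac iM(s_M-s_0)\bigr|\le\beta w\quad\text{for all }i.\]
We write $r_i=(s_{i-1},s_i)$.
\end{definition}

Every band has at least one and at most $M^{\Oh(M)}$ routes.

\begin{definition}
For $j\in[1,J]$ let $\kappa_j=\min(J,j+\lambda)$, and for $k\in[1,\kappa_j]$ let $N_{j,k}=\min(M,4^{j+\lambda-k})$. Divide the children of an internal node $v$ into $N_{j,k}$ equal consecutive groups. A \emph{seed} specifies, for all such $v,j,k$ and all $t\in[1,R]$, a set $S_{v,t,j,k}$ containing one child from each group.
\end{definition}

Given a seed, we define functions $U_v^{t,j}$ for each round $t\in[0,R]$ and precision $j\in[0,J]$, and abbreviate $U_v^t=U_v^{t,J}$. If $t=0$ or $j=0$, then $U_v^{t,j}=G_v$. Now let $t,j\ge1$. At a leaf, $U_v^{t,j}=F_v$.

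At an internal node, consider a band $(q,\beta)$ and give its routes the costs
\[C^\tau(r)=\sum_iU_i^\tau(r_i).\]
Let $\pi^t$ be obtained from $C^0,\ldots,C^{t-1}$ by Lemma~\ref{lm:learn}, with $\omega=8M\beta w$. A fixed procedure rounds it to a distribution with dyadic probabilities of $\Oh(\log n)$ bits, within total variation distance $1/n$. From now on $\pi^t$ is the rounded distribution. Put $Y_i^k=\sum_r\pi^t(r)\,U_i^{t,k}(r_i)$, so that $\sum_iY_i^J=\E_{\pi^t}C^t$. We estimate this sum by
\[V^{t,j}(q,\beta)=\sum_iY_i^0+\sum_{k=1}^{\kappa_j}\frac M{N_{j,k}}\sum_{i\in S_{v,t,j,k}}(Y_i^k-Y_i^{k-1}).\]
Finally, $U_v^{t,j}(p)$ is the infimum of $U_v^{t-1}(p)$ and of the terms
\begin{equation}\label{eq:term}
\max\bigl\{V^{t,j}(q,\beta)+\eta w,\;G_v(q)-w\bigr\}+2\norm{p-q}
\end{equation}
over all bands. Bob's output is $U=U_{\mathrm{root}}^R$. Alice chooses a seed for which~\eqref{eq:goal} holds. She sends those sets of the seed, and those leaf functions, on which $U$ depends.

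\subsection{Analysis}
The first two lemmas hold for every seed.

\begin{lemma}\label{lm:basic}
Each $U_v^{t,j}$ is $2$-Lipschitz and lies between $G_v-w_v$ and $G_v$, and $U_v^t\le U_v^{t-1}$. Only the $M^{\Oh(1)}$ bands with $\norm{p-q}\le w_v$ affect $U_v^{t,j}(p)$. For every route $r$ of a band $(q,\beta)$,
\begin{equation}\label{eq:regret}
\sum_{t=1}^R\E_{\pi^t}C^t\le\sum_{t=1}^RC^t(r)+R\eta w+\Oh\bigl(Mw\sqrt{\beta\log M}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The term~\eqref{eq:term} is $2$-Lipschitz in $p$ and is at least $G_v(p)-w+\norm{p-q}$. The first two sentences follow by induction on $t$. In particular $C^t(r)$ is non-increasing in $t$ and falls by at most $w$ in total. Two routes $r,r'$ of a band satisfy $\norm{r_i-r'_i}\le4\beta w$, so their costs differ by at most $8M\beta w=\omega$. Thus Lemma~\ref{lm:learn} applies, with $\ln|\mathcal A|=\Oh(M\log M)$. Rounding $\pi^t$ costs at most $\omega/n\le\eta w$ per round.
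\end{proof}

\begin{lemma}\label{lm:size}
Alice's message consists of $m^{\Oh(\delta)}$ functions and $m^{\Oh(\delta)}$ bits.
\end{lemma}
\begin{proof}
Bob already knows the functions with $t=0$ or $j=0$, so we do not count them. Otherwise, the definition for a triple $(v,t,j)$ with $v$ internal refers to:
\begin{enumerate}[1)]
\item $(i,t,k)$ and $(i,t,k-1)$, for $k\le\kappa_j$ and $i\in S_{v,t,j,k}$;
\item $(v,t-1,J)$, and $(i,\tau,J)$ for all children $i$ and all $\tau<t$.
\end{enumerate}
This list does not depend on $p$ or on the band. Let $A=4J\cdot4^\lambda$ and $Q=2(MR+2)4^J$. We claim that if $v$ has height $h$, then at most $4^jA^hQ^t$ triples are reachable from $(v,t,j)$. This is clear at a leaf. By induction on $h+t$, references of the first kind contribute at most
\[\sum_{k\le\kappa_j}2\cdot4^{j+\lambda-k}\cdot4^kA^{h-1}Q^t\le\tfrac12\,4^jA^hQ^t.\]
The second kind and the triple itself contribute at most $(MR+2)4^JA^hQ^{t-1}=\frac12A^hQ^t$. This proves the claim.

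Now $A=\Oh(\log^5M)$, so $A^D=m^{\log A/\log M}=m^{\Oh(\delta)}$. Also $4^JQ^R=2^{\Oh(\log^{0.96}n)}\le m^\delta$. For each triple reachable from $(\mathrm{root},R,J)$, Alice sends its name and either one leaf function or at most $J$ subsets of $[1,M]$.
\end{proof}

It remains to show that a suitable seed exists. Call a seed \emph{good} if
\[|V^{t,J}(q,\beta)-\E_{\pi^t}C^t|\le\eta w_v\]
for every internal node $v$, every $t\ge1$ and every band with $q\in[-n^2,n^2]^2$.

\begin{lemma}\label{lm:good}
If all choices in the seed are independent and uniform, it is good with probability at least $1/2$.
\end{lemma}
\begin{proof}
We use the sub-Gaussian norm $\sg\zeta=\inf\{u>0:\E e^{\zeta^2/u^2}\le2\}$. It satisfies $\sg\zeta\le2\sup|\zeta|$ and $\Pr[|\zeta|>x]\le2\exp(-x^2/\sg\zeta^2)$. For independent variables of mean zero, $\sg{\sum\zeta_i}^2=\Oh(\sum\sg{\zeta_i}^2)$~\cite[Proposition 2.6.1]{Ver18}. For any $N\ge2$ variables, $\sg{\max|\zeta_i|}=\Oh(\sqrt{\log N})\max\sg{\zeta_i}$~\cite[Lemma 2.2.2]{VW96}.

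Fix $t\ge1$ and condition on the sets of all earlier rounds. This fixes every $U_v^{t-1}$ and every $\pi^t$. The functions $U_v^{t,j}$ then depend only on the sets of round $t$ in the subtree of $v$, so different children of a node are independent. We show by induction on the height that
\begin{equation}\label{eq:coupling}
\sg{U_v^{t,j}(p)-U_v^t(p)}\le2^{1-j}w_v\qquad\text{for all }p\text{ and }j.
\end{equation}
For $j=0$ this follows from Lemma~\ref{lm:basic}. At a leaf with $j\ge1$ the difference is zero.

Let $v$ be internal, let $j\ge1$, and fix a band. By induction and the triangle inequality, $\sg{Y_i^k-Y_i^J}\le2^{1-k}w/M$. So $\Delta_i^k=Y_i^k-Y_i^{k-1}$ has norm at most $6\cdot2^{-k}w/M$. We have
\[V^{t,j}-\E_{\pi^t}C^t=\sum_i(Y_i^{\kappa_j}-Y_i^J)+\sum_{k=1}^{\kappa_j}\Bigl[\frac M{N_{j,k}}\sum_{i\in S_{v,t,j,k}}\Delta_i^k-\sum_i\Delta_i^k\Bigr].\]
The first sum is zero if $\kappa_j=J$, and otherwise has norm at most $2^{1-j-\lambda}w$. The $k$th bracket is zero if $N_{j,k}=M$. Otherwise it is a sum of $N=4^{j+\lambda-k}$ independent variables of mean zero, one for each group. The sampled child is independent of the $\Delta_i^k$, so each of these variables has norm at most $12\cdot2^{-k}w/N$. The bracket therefore has norm $\Oh(2^{-k}w/\sqrt N)=\Oh(2^{-j-\lambda}w)$. As $2^\lambda\ge J^2$, we obtain
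\begin{equation}\label{eq:noise}
\sg{V^{t,j}-\E_{\pi^t}C^t}=\Oh(2^{-j}w/J),
\end{equation}
with an absolute constant.

By Lemma~\ref{lm:basic}, $|U_v^{t,j}(p)-U_v^t(p)|$ is at most the maximum of $|V^{t,j}-V^{t,J}|$ over a fixed set of $M^{\Oh(1)}$ bands. By~\eqref{eq:noise} its norm is $\Oh(2^{-j}w\sqrt{\log M}/J)$. Since $J=33\log M$ and $M$ is large, this proves~\eqref{eq:coupling}.

For $j=J$, the norm in~\eqref{eq:noise} is at most $2^{-J}w=\eta w/M^{11}$. Each condition in the definition of a good seed thus fails with probability at most $2\exp(-M^{22})\le2\exp(-M^2\log n)$. There are $n^{\Oh(1)}$ conditions, and a union bound completes the proof.
\end{proof}

\begin{lemma}\label{lm:accuracy}
Every good seed satisfies~\eqref{eq:goal}.
\end{lemma}
\begin{proof}
\emph{Lower bound.} We show by induction on height and round that $U_v^t(p)\ge F_v(p)$ whenever $\norm p_\infty\le n+5Km\cdot\mathrm{depth}(v)$. This is clear at leaves and for $t=0$. Otherwise take a band with $\norm{p-q}\le w$. The coordinates of its routes are at most $\norm p_\infty+5Km\le n^2$ in absolute value. Hence $C^t(r)\ge\sum_iF_i(r_i)\ge F_v(q)$ for every route. As the seed is good, the term~\eqref{eq:term} with $j=J$ is at least $F_v(q)+2\norm{p-q}\ge F_v(p)$.

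\emph{Upper bound.} Fix $p\in[-n,n]^2$ and let $\Phi=F(p)$. If $\Phi\ge Mm$, then $U(p)\le\Phi+m$ suffices, so assume $\Phi<Mm\le n$. Choose $\sigma_0,\ldots,\sigma_m$ with $(\sigma_0,\sigma_m)=p$ which attain the product $F(p)$. They exist because the leaf functions are continuous and at least $|s-s'|$. The latter also gives
\[\sum_{a=1}^m|\sigma_a-\sigma_{a-1}|\le\Phi,\]
so all $|\sigma_a|\le2n$. For a node $v$ with leaves $a+1,\ldots,b$ put
\[p_v=(\sigma_a,\sigma_b),\qquad x_v=\frac{\sigma_b-\sigma_a}{w_v},\qquad E_v=\frac1R\sum_{t=1}^R\bigl(U_v^t(p_v)-F_v(p_v)\bigr).\]
At an internal node, $F_v(p_v)=\sum_iF_i(p_i)$ by optimality, and the slope $x_v$ is the mean of the children's slopes. Always $E_v\le w_v$, and $E_v=0$ at a leaf. Since the functions do not increase with $t$, we have $U(p)-\Phi\le E_{\mathrm{root}}$.

Call an internal node \emph{steep} if it has a child with $|x_i|>K$. Call it \emph{calm} if neither it nor any ancestor is steep. Below a steep node $v$ the sequence $\sigma$ moves by at least $Kw_v/M=Mw_v$. The topmost steep nodes have disjoint sets of leaves, so their total weight is at most $\Phi/M$.

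For a calm node let $\xi_v^2=\frac1M\sum_i(x_i-x_v)^2$, with $0\le\xi_v\le K$. Then $w_v\xi_v^2=\sum_iw_ix_i^2-w_vx_v^2$. The sum of this identity over calm nodes telescopes. The positive terms which remain belong to non-calm children of calm nodes. These have disjoint sets of leaves and slopes at most $K$ in absolute value, so
\[\sum_{v\text{ calm}}w_v\xi_v^2\le K^2m.\]

Fix a calm node $v$. At the borders of its children, $\sigma$ deviates from the straight line between its two end values by at most $\frac wM\sum_i|x_i-x_v|\le w\xi_v$. Round these $M+1$ values to the nearest grid points. We obtain a route $r$ in a band $(q,\beta_v)$, where $\beta_v$ is the least power of two which is at least $\xi_v+\eta$. Here $\eta\le\beta_v\le4K$, and $\norm{p_v-q}$ and all $\norm{p_i-r_i}$ are at most $\eta w/M$. By Lemma~\ref{lm:basic}, every route of this band costs at least $G_v(q)-w$. As the seed is good, \eqref{eq:term} and the Lipschitz property give
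\[U_v^t(p_v)\le\E_{\pi^t}C^t+3\eta w,\qquad C^t(r)\le\sum_iU_i^t(p_i)+2\eta w.\]
Averaging over $t$ and applying~\eqref{eq:regret},
\begin{equation}\label{eq:step}
E_v\le\sum_iE_i+6\eta w_v+\Oh\Bigl(\frac{M\sqrt{\log M}}R\Bigr)w_v\sqrt{\beta_v}.
\end{equation}

Summing over calm nodes, $\sum w_v\le Dm\le M^{20}m$ and $\sum w_v\beta_v^2\le8\sum w_v(\xi_v^2+\eta^2)\le16K^2m$. By H\"older's inequality,
\[\sum w_v\sqrt{\beta_v}\le(M^{20}m)^{3/4}(16K^2m)^{1/4}=2M^{16}m.\]
We now add~\eqref{eq:step} over all calm nodes and use $E_v\le w_v$ at the topmost steep nodes. With $R=M^{19}$ this yields
\[E_{\mathrm{root}}\le\frac\Phi M+\frac{6m}{M^2}+\Oh\Bigl(\frac{m\sqrt{\log M}}{M^2}\Bigr)\le\frac{\Phi+m}M.\qedhere\]
\end{proof}

Lemmas~\ref{lm:size}, \ref{lm:good} and~\ref{lm:accuracy} together prove Theorem~\ref{th:comm}.

\section{Streaming algorithm}
We now prove Theorem~\ref{th:stream}. Everything below holds with or without substitutions. We first express edit distances as products.

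\begin{definition}
Let $\Pi=\{0,\ldots,|P|\}$. The \emph{envelope} of a function $f$ on $\Pi^2$ is the function $p\mapsto\min_{q\in\Pi^2}(f(q)+\norm{p-q})$ on $\mathbb R^2$. A \emph{table} is the envelope of a non-negative integer function. For a string $X$, the table $H_X$ is the envelope of
\[f_X(a,b)=\begin{cases}\ED(X,P[a+1,b])&\text{if }a\le b,\\|X|+a-b&\text{if }a\ge b.\end{cases}\]
\end{definition}

A table is $1$-Lipschitz and is the envelope of its own restriction to $\Pi^2$.

\begin{lemma}\label{lm:tables}
\begin{enumerate}[(i)]
\item $H_X=f_X$ on $\Pi^2$. Everywhere, $H_X(a,b)\ge\bigl|b-a-|X|\bigr|$, $H_X\ge\mu(X)$ and $|H_X-H_Z|\le\ED(X,Z)$.
\item The product of two tables is a table, and its infimum is attained at some $c\in\Pi$.
\item $H_{XX'}=H_X\otimes H_{X'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The two formulas agree when $a=b$, and each changes by at most one under a unit step. So $f_X$ is $1$-Lipschitz and agrees with its envelope. The inequalities are immediate for $f_X$ and $f_Z$, and they pass to envelopes.

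(ii) For a table $H$ and any $(a,c)$ there is $c'\in\Pi$ with $H(a,c)\ge H(a,c')+|c-c'|$. Moving $c$ to $c'$ increases the second factor by at most $|c-c'|$, so we may take $c\in\Pi$. The same observation for the outer coordinates shows that the product at $p$ is at least its value at some $q\in\Pi^2$ plus $\norm{p-q}$. Being $1$-Lipschitz, the product is the envelope of its restriction to $\Pi^2$.

(iii) By (ii) it suffices to consider $a,b,c\in\Pi$. If $c>\max(a,b)$, then decreasing $c$ by one lowers $f_{X'}(c,b)$ by one and raises $f_X(a,c)$ by at most one. The case $c<\min(a,b)$ is symmetric, so we may take $c$ between $a$ and $b$. For $a\le b$ the claim is now the usual splitting of an alignment. For $a>b$ both sides equal $|XX'|+a-b$.
\end{proof}

A product of $n^{\Oh(1)}$ tables can be evaluated at a point by halving the list and trying every $c\in\Pi$. This takes $n^{\Oh(\log n)}$ evaluations of factors, and $\Oh(\log^2n)$ bits beyond the space for one of them. Taking single symbols as factors, we can evaluate $H_Z$ in $\Oh(\log^2n)$ bits whenever we have access to $Z$.

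\subsection{Text processing}
For each level $\ell\ge0$ the algorithm cuts a prefix of the text into \emph{$\ell$-blocks}. Each $\ell$-block $X$ will satisfy:
\begin{enumerate}[(B1)]
\item $\mu(X)\ge m^\ell$;
\item it has a stand-in $Z_X$, a concatenation of at most $\ell+1$ substrings of $P$, with $\ED(X,Z_X)\le3m^\ell$;
\item it has a \emph{record} from which we can evaluate a table $\tilde H_X$ with $H_X\le\tilde H_X\le(1+9/M)^\ell H_X$.
\end{enumerate}
As $\mu(X)\le n$, property (B1) limits the levels to $\ell\le L=\lfloor\log_mn\rfloor\le\log\log n$. Since $M\ge(\log n)^{1/20}$ and $\eps\ge(\log n)^{-1/21}$,
\begin{equation}\label{eq:loss}
(1+9/M)^L\le1+\eps/2\le2.
\end{equation}

A $0$-block ends as soon as the symbols read since the previous $0$-block no longer form a substring of $P$. Until then these symbols, which we call the \emph{tail}, are kept as an occurrence in $P$ and updated by scanning $P$. A $0$-block has $\mu(X)=1$. Its stand-in is $X$ without the last symbol. Its record is the stand-in together with that symbol, and $\tilde H_X=H_X$.

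An $\ell$-block is \emph{pending} if it is not yet part of an $(\ell+1)$-block. Whenever an $\ell$-block is completed, let $X_1,\ldots,X_u$ be the pending $\ell$-blocks and $X=X_1\cdots X_u$. We compute
\[\nu_u=\min_{a,b\in\Pi,\;a\le b}(\tilde H_{X_1}\otimes\cdots\otimes\tilde H_{X_u})(a,b),\]
which lies between $\mu(X)$ and $2\mu(X)$ by Lemma~\ref{lm:tables} and~\eqref{eq:loss}. If $u=m$ or $\nu_u\ge2m^{\ell+1}$, we declare $X$ an $(\ell+1)$-block. Property (B1) follows from~\eqref{eq:super} in the first case and from $\nu_u\le2\mu(X)$ in the second.

\textbf{The stand-in.} Let $Y$ be a substring of $P$ attaining $\nu_{u-1}$, or the empty string if $u=1$. No block was declared at the previous step, so $\ED(X_1\cdots X_{u-1},Y)<2m^{\ell+1}$. We set $Z_X=YZ_{X_u}$. Its distance from $X$ is at most $2m^{\ell+1}+3m^\ell\le3m^{\ell+1}$, which gives (B2).

\textbf{The record.} Pad the list $X_1,\ldots,X_u$ to length $m$ with empty strings, which have empty stand-ins and exact tables. Let $\rho=8m^\ell$ and define the tables
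\[G'_i=H_{Z_{X_i}}+3m^\ell,\qquad F'_i=\min(\tilde H_{X_i},G'_i).\]
By Lemma~\ref{lm:tables}(i), $H_{X_i}\le F'_i\le G'_i\le H_{X_i}+\rho$. With $o_i=|X_1\cdots X_i|$, put
\[F_i(s,s')=F'_i(o_{i-1}+\rho s,\;o_i+\rho s')/\rho,\]
and obtain $G_i$ from $G'_i$ in the same way. These functions are $1$-Lipschitz, and $F_i(s,s')\ge|s-s'|$ by Lemma~\ref{lm:tables}(i). They therefore form an instance of Problem~\ref{prob:comm}.

To $(a,b)\in\Pi^2$ corresponds the point $p=(a/\rho,(b-|X|)/\rho)\in[-n,n]^2$. The algorithm plays Alice. It tries all bit strings of the length allowed by Lemma~\ref{lm:size}, until one describes the reachable part of a seed for which~\eqref{eq:goal} holds at all of these points. By Theorem~\ref{th:comm} it finds one. The record of $X$ consists of:
\begin{enumerate}[1)]
\item this bit string;
\item the lengths and stand-ins of all the $X_i$, which determine every $G_v$;
\item the records of only those $X_i$ whose functions Alice sends.
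\end{enumerate}
This is enough to play Bob. We let $\tilde H_X$ be the envelope of $(a,b)\mapsto\lfloor\rho U(p)\rfloor$.

To verify (B3), note that $\rho F(p)=(F'_1\otimes\cdots\otimes F'_m)(a,b)$ lies between $H_X(a,b)$ and $(1+9/M)^\ell H_X(a,b)$. By (B1), $\rho m=8m^{\ell+1}\le8H_X(a,b)\le8\rho F(p)$. The additive error in~\eqref{eq:goal} is thus a relative error:
\[H_X(a,b)\le\rho U(p)\le(1+9/M)\rho F(p)\le(1+9/M)^{\ell+1}H_X(a,b).\]
Rounding down preserves both bounds because $H_X(a,b)$ is an integer. Taking envelopes extends them to $\mathbb R^2$.

The algorithm keeps the tail and the latest $B=\lceil24m/\eps\rceil$ blocks of each level, each with its endpoints in the text, its stand-in and its record. These include all pending blocks.

\subsection{Edit distance}
Consider a query with suffix $X$ and substring $Y=P[a+1,b]$, and let $d=\ED(X,Y)$. Using the stored endpoints, we find the least $\ell$ such that $X$ contains fewer than $B$ whole $\ell$-blocks.

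\textbf{Case 1: $\ell=0$.} The stored $0$-blocks and the tail cover $X$. We have access to all of its symbols and compute $d$ exactly.

\textbf{Case 2: $\ell\ge1$.} Now $X$ contains $B$ whole $(\ell-1)$-blocks, so by~\eqref{eq:super},
\begin{equation}\label{eq:large}
d\ge Bm^{\ell-1}\ge24m^\ell/\eps.
\end{equation}
Fewer than $m<B$ of these blocks are pending. Hence $X$ starts inside an $\ell$-block $X^\star$, which by the choice of $\ell$ is among the latest $B$. Write $X=X_0X_1\cdots X_u$. Here $X_0$ is a suffix of $X^\star$, and the other pieces are the later $\ell$-blocks, the pending blocks of levels $\ell-1,\ldots,0$, and the tail. We have a table for each of these other pieces, using the exact one for the tail.

Let $Z_0$ be the suffix of $Z_{X^\star}$ of length $\min(|X_0|,|Z_{X^\star}|)$. We output
\[\tilde d=(H_{Z_0}\otimes\tilde H_{X_1}\otimes\cdots\otimes\tilde H_{X_u})(a,b)+6m^\ell.\]

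\begin{lemma}
$d\le\tilde d\le(1+\eps)d$.
\end{lemma}
\begin{proof}
An optimal alignment of $X^\star$ with its stand-in maps $X_0$ to a suffix $Z'$ with $\ED(X_0,Z')\le3m^\ell$. The lengths of $X_0$ and $Z'$ differ by at most $3m^\ell$, and hence so do those of $Z_0$ and $Z'$. These two are suffixes of the same string, so $\ED(X_0,Z_0)\le6m^\ell$. It follows that
\[H_{X_0}\le H_{Z_0}+6m^\ell\le H_{X_0}+12m^\ell.\]
By (B3), \eqref{eq:loss} and Lemma~\ref{lm:tables}(iii), we get $d\le\tilde d\le(1+\eps/2)d+12m^\ell$. By~\eqref{eq:large}, the last term is at most $\eps d/2$.
\end{proof}

\subsection{Analysis}
Let $\mathrm{size}(\ell)$ be the largest number of bits in a record of level $\ell$. Then $\mathrm{size}(0)=\Oh(\log n)$, and by Theorem~\ref{th:comm},
\[\mathrm{size}(\ell+1)\le m^{\Oh(\delta)}\cdot\mathrm{size}(\ell)+\Oh(m\log^2n).\]
Since $m^L\le n$ and $m\le n^\delta$, every record has $n^{\Oh(\delta)}$ bits. We keep at most $(L+1)B=n^{\Oh(\delta)}$ of them.

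We must also account for scratch space. Bob evaluates $U$ at a point by a recursion of depth at most $D+R$, because each call lowers the height or the round and raises neither. By Lemma~\ref{lm:basic}, a call makes $M^{\Oh(M)}$ further calls, and we store their results. All arguments, and all values of the leaf functions and of the $G_v$, are dyadic numbers of $\Oh(\log n)$ bits. Averaging over $\pi^t$ adds $\Oh(\log n)$ bits per unit of height, so all values can be kept exactly in $\Oh(\log^2n)$ bits. The recursion thus needs $M^{\Oh(M)}\le m$ bits, plus the space for evaluating one table of the level below. Any $\tilde H_X$ can therefore be evaluated in $\Oh(mL)$ bits. Products are evaluated by halving, and the search for Alice's message holds one candidate at a time. The total space is $n^{\Oh(\delta)}$ bits, which completes the proof of Theorem~\ref{th:stream}.

Finally, suppose that random bits are available. We can then draw the reachable part of the seed at random, from the root down, and test it as before. By Lemmas~\ref{lm:good} and~\ref{lm:accuracy}, at most two trials are needed in expectation. One entry of a table unfolds over all levels into
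\[\bigl(n^{\Oh(1)}M^{\Oh(M(D+R))}\bigr)^L\le n^{\Oh(\log n)}\]
evaluations of tables of accessible strings. The expected running time is therefore $n^{\Oh(\log n)}$, with the same space and no probability of error.

\end{document}
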